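\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hZ}{\widehat{\mathcal{Z}}}
\newcommand{\ax}{\mathbf{a}}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Flat sphere bundles and bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete groups of orientation-preserving homeomorphisms and $C^r$ diffeomorphisms of the $2$-sphere are not boundedly acyclic: their real bounded cohomology is infinite dimensional in degree five or in degree six. This settles the bounded acyclicity problem for spheres in dimension two, with the opposite answer to the one Zhou obtained for diffeomorphisms in dimensions at least four. We build almost cocycles by counting pseudo-Anosov axes with weights read off four marked points, and show that they violate an inequality which holds for all bounded $2$-cocycles on the stabilizer of three points. It follows that the homeomorphism group of the $3$-ball is not boundedly acyclic either.
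\end{abstract}

\maketitle

\section{Introduction}

The inequalities of Milnor \cite{M} and Wood \cite{W} say that the Euler class of flat circle bundles is bounded. It is natural to look for bounded characteristic classes of flat $S^n$-bundles, that is, to study the real bounded cohomology $H^*_b$ of the discrete groups $\Diff^r_+(S^n)$. Here $r\in\{0,1,\ldots,\infty\}$, and $\Diff^0$ stands for $\Homeo$. Monod and Nariman \cite{MN} showed that for $n=1$ one gets the polynomial ring on the bounded Euler class. They also proved that $H^2_b$ and $H^3_b$ vanish for all $n\geq 2$, and answered a question of Ghys by showing $H^4_b(\Homeo_+(S^3))=0$. Fournier-Facio, Monod and Nariman \cite{FMN} then proved that $\Diff^r_+(\R^n)$ is \emph{boundedly acyclic}, meaning that its bounded cohomology vanishes in all positive degrees. They deduced that no power of the Pontryagin class of flat topological $S^2$-bundles is bounded.

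These results leave open whether the groups $\Diff^r_+(S^n)$ are boundedly acyclic for $n\geq 2$; see \cite[Question~6.7]{FMN} and \cite[Section~7]{MN}. Zhou \cite{Z} proved that they are when $n\geq 4$ and $r\geq 1$, and explained why his method does not reach $n=2,3$. For the $2$-sphere, to our knowledge, no non-zero class of positive degree has been found. The quasimorphisms of Bowden, Hensel and Webb \cite{BHW} live on surfaces of positive genus, and the classes on the sphere constructed by Brandenbursky \cite{Bra} require an invariant measure. Our main theorem is the following.

\begin{thm} \label{mainthm}
For every $r\in\{0,1,\ldots,\infty\}$, the vector space
\[
H^5_b(\Diff^r_+(S^2);\R)\oplus H^6_b(\Diff^r_+(S^2);\R)
\]
is infinite dimensional. In particular, neither $\Homeo_+(S^2)$ nor any of the groups $\Diff^r_+(S^2)$ is boundedly acyclic.
\end{thm}

\noindent The proof does not decide which of the two summands is infinite dimensional. It produces $5$-cochains with arbitrarily small coboundary which stay away from all coboundaries. Such cochains either lie near non-trivial cocycles or force $H^6_b$ to be non-Hausdorff. The latter mechanism goes back to Matsumoto and Morita \cite{MM} and to Soma \cite{So}.

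Restriction to the boundary identifies the bounded cohomology of the homeomorphism group of a ball with that of the sphere \cite{FMN}, so we also obtain:

\begin{cor} \label{corball}
The group $\Homeo_+(D^3)$ has infinite dimensional bounded cohomology in degree five or in degree six.
\end{cor}

\noindent Theorem~\ref{mainthm} comes from comparing two estimates. Mark four points on the sphere, two in each of two disjoint disks, and let $a$ be a diffeomorphism supported in the annulus between the disks. In Section~\ref{axes} we construct almost cocycles which detect $a$, whatever happens inside the disks. They are counting functions in the spirit of Brooks \cite{Br}. If one of the four points is forgotten, one of the disks is large enough to contain a conjugate of any finite subset of the stabilizer of the other three. In Section~\ref{proofs} we use this to show that a bounded cocycle coming from three points cannot detect $a$ in this way.

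\section{Pseudo-Anosov axes and almost cocycles} \label{axes}

Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of $\Sigma=S^2$, with one-pronged singularities allowed. We give $\Sigma$ the singular flat metric in which $f$ stretches the horizontal foliation by $\lambda>1$ and contracts the vertical one by the same factor. We call a singularity with at least three prongs a \emph{zero}, and we require $f$ to have at least three zeros. For an example, let a hyperbolic element of $SL(2,\Z)$ act on the sphere $T^2/\pm 1$. View the tetrahedral quotient map $S^2\to S^2/A_4$ as a covering of this sphere branched over three of its four cone points, with local degrees $2,3,3$. Some power of the map lifts, and the lift has eight zeros.

Both foliations are minimal and uniquely ergodic \cite{FLP}, so a homeomorphism which preserves or exchanges them is affine. Let $\hZ$ be the group of these homeomorphisms, and $\cZ$ the subgroup preserving each foliation. The derivative map on the affine group has finite kernel and discrete image \cite{V}, so $\langle f\rangle$ has finite index in $\hZ$. After passing to a power, we may assume that $f$ fixes the zeros, is centralized by $\cZ$ and inverted by $\hZ\setminus\cZ$, and has ten regular fixed points in distinct $\hZ$-orbits.

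A \emph{segment} is a straight arc of length at most $1$ with no singularity in its interior. A \emph{rectangle} is an embedded open Euclidean rectangle with horizontal and vertical sides. Let $N_0\geq 1$ bound the number of common points of two non-parallel segments, and fix small squares $E_0,\ldots,E_{N_0}$ with disjoint closures, away from the singularities. A path \emph{crosses} a square horizontally if some subpath stays in the open middle horizontal third and joins the open left third to the open right third. Vertical crossings are defined likewise. A path is \emph{wide} if it crosses every $E_i$ horizontally, and \emph{tall} if it crosses every $E_i$ vertically. These are open conditions, and a wide path meets a tall one in more than $N_0$ points.

Long leaf segments are nearly dense. So if a path has horizontal extent at least $\epsilon$ in a rectangle with sides at most $M$, then its image under $f^j$ is wide for all $j\geq j_0(\epsilon,M)$. The same holds for vertical extent, $f^{-j}$ and tall. A path of definite diameter has definite extent in some small square, so for each $c>0$ there is $j(c)$ with
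\begin{equation} \label{big}
\operatorname{diam}\alpha\geq c \quad\Longrightarrow\quad f^{j(c)}\alpha \text{ is wide, or } f^{-j(c)}\alpha \text{ is tall.}
\end{equation}
Passing to a power of $f$ once more, we find $\eta>0$ such that, for $\alpha'$ within $2\eta$ of $\alpha$,
\begin{equation} \label{mono}
\begin{aligned}
&\alpha \text{ crosses some } E_i \text{ horizontally} &&\Longrightarrow\quad f\alpha' \text{ is wide},\\
&\alpha \text{ crosses some } E_i \text{ vertically} &&\Longrightarrow\quad f^{-1}\alpha' \text{ is tall}.
\end{aligned}
\end{equation}
We take $\eta$ much smaller than the squares, than fixed standard neighborhoods of the zeros, and than the uniform distance from the identity to any other element of $\hZ$. We fix a finite set $\mathcal R$ of coset representatives of $\langle f\rangle$ in $\hZ$, and put $\nu=[\cZ:\langle f\rangle]$.

We think of a homeomorphism $A$ of $\Sigma$ as a \emph{frame}: a point or path has a property \emph{in $A$} if its image under $A^{-1}$ has it. Put
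\[
d(A,B)=\sup_x\, \dist(A^{-1}x,B^{-1}x).
\]
This metric is left invariant, and $d(Af^{\pm1},Bf^{\pm1})\leq\lambda\, d(A,B)$. For a frame $\tau$, a \emph{$\tau$-segment} is the image of a segment under $\tau$. Define
\[
P_A(\tau)=\max\{\,j\in\Z : \text{some $\tau$-segment is wide in } Af^j\,\},
\]
and let $P'_A(\tau)$ be the least $j$ such that some $\tau$-segment is tall in $Af^j$. By (\ref{mono}), the first condition persists when $j$ decreases and the second when $j$ increases. They never hold for the same $j$, since the two segments could be perturbed to be non-parallel. In every frame some $\tau$-segment has definite diameter, because any two points are joined by boundedly many segments. So by (\ref{big}) the gap between the two ranges of $j$ is uniformly bounded. Neither range is all of $\Z$, by uniform continuity of $A^{-1}\tau$. Thus both numbers are finite, and $0<P'_A(\tau)-P_A(\tau)\leq C$ for a constant $C$.

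We have $P_{Af^j}(\tau)=P_A(\tau)-j$. After shrinking $\eta$ by the factor $\lambda^2$, (\ref{mono}) also gives
\begin{equation} \label{robust}
d(A,B)\leq 2\eta \quad\Longrightarrow\quad
\begin{cases}
P_B(\tau)\geq -1 & \text{if } P_A(\tau)\geq 0,\\
P_B(\tau)\leq 1 & \text{if } P_A(\tau)\leq 0.
\end{cases}
\end{equation}

\subsection{Rigidity of deep frames} \label{rigidity} \

Fix a non-principal ultrafilter $\omega$ on $\N$. In this subsection, up to Corollary~\ref{gap}, frames, points and paths are \emph{sequences} of such objects. Conditions are required to hold for $\omega$-almost all terms, and numerical quantities are replaced by their limits along $\omega$. Thus $P_A(\tau)\in\Z\cup\{\pm\infty\}$. The integers $j$ are constant along the sequence. Statements about sequences yield uniform estimates for single frames in the usual way, by applying them to a sequence of counterexamples.

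A path is \emph{horizontal} in $A$ if it is tall in no $Af^j$. Equivalently, in $A$ all of its subpaths lying in rectangles of bounded size have vertical extent zero. In particular, a concatenation of boundedly many horizontal paths is horizontal. A path is \emph{fully wide} in $A$ if it is wide in every $Af^j$. It \emph{shrinks forward} in $A$ if its diameter in $Af^j$ tends to $0$ as $j\to+\infty$. The terms \emph{vertical}, \emph{fully tall} and \emph{shrinks backward} are defined symmetrically. The discussion above gives the following facts in any frame $A$, together with their vertical versions.
\begin{enumerate}
\item[(a)] A horizontal path is fully wide or shrinks forward. A path which is both horizontal and vertical has diameter zero.
\item[(b)] A path disjoint from a fully wide path is horizontal.
\item[(c)] $P_A(\tau)=+\infty$ if and only if all $\tau$-segments are horizontal, if and only if some $\tau$-segment is fully wide.
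\end{enumerate}

An element $\zeta\in\hZ$ sends a segment to a concatenation of boundedly many segments, and it preserves or exchanges horizontal and vertical paths. So by (c), if $P_A(\tau)$ is finite, then so are $P_A(\tau\zeta)$ and $P_{A\zeta}(\tau)$. For single frames, normalizing $P_A(\tau)=0$, we get
\begin{equation} \label{lip}
|P_A(\tau\zeta)-P_A(\tau)|\leq C_\zeta, \qquad |P_{A\zeta}(\tau)\mp P_A(\tau)|\leq C_\zeta,
\end{equation}
with the upper sign for $\zeta\in\cZ$. Since $P_B(Bf^j)=0$ for a fixed $j$, it follows from (\ref{robust}) and (\ref{lip}) that $P_A(B)$ is uniformly bounded when $d(A,B)\leq 2\eta$.

A pair of points is \emph{$A$-generic} if its distance in $Af^j$ tends to zero neither as $j\to+\infty$ nor as $j\to-\infty$. By (a), a horizontal path joining such a pair is fully wide. If the path is cut into boundedly many pieces, then one of the pieces is fully wide. We say that \emph{$B$ sees $A$} if there are $c>0$ and a set of integers $j$, unbounded above and below, for which every ball of radius $c$ in $Bf^j$ misses both points of some $A$-generic pair. The second part of the next proposition plays the role of Behrstock's inequality for subsurface projections \cite{Be}.

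\begin{prop} \label{behr}
Suppose that $B$ sees $A$.
\begin{enumerate}
\item[(i)] Let $\alpha$ shrink forward or backward in $B$. If $P_A(B)=+\infty$, then $\alpha$ is horizontal in $A$. If $\alpha$ is fully wide in $A$, then $P_A(B)=+\infty$.
\item[(ii)] Suppose $P_A(B)=+\infty$, $P_A(\tau)=-\infty$ and $P_A(\tau')\neq+\infty$. If $P_B(\tau)$ is infinite, then $P_B(\tau')=P_B(\tau)$.
\end{enumerate}
The same holds with the signs reversed and the two directions exchanged.
\end{prop}

\begin{proof}
(i) In a suitable frame $Bf^j$, the path $\alpha$ lies in a very small disk far from both points of an $A$-generic pair. Join these points by a path $\gamma$ which avoids the disk and consists of boundedly many $B$-segments. If $P_A(B)=+\infty$, then $\gamma$ is horizontal in $A$, hence fully wide, and $\alpha$ is horizontal by (b). If $\alpha$ is fully wide in $A$, then $\gamma$ is horizontal by (b). So one of its segments is fully wide, and $P_A(B)=+\infty$.

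(ii) For some $j$ there are a $\tau$-segment $\alpha$ and a $\tau'$-segment $\alpha'$ which, in $Af^j$, lie in $E_0$ and $E_1$ respectively and cross them vertically. They are disjoint. Neither is horizontal in $A$, so by (i) neither shrinks in $B$. Say $P_B(\tau)=+\infty$. In $B$, the path $\alpha$ is then horizontal, hence fully wide. So $\alpha'$ is horizontal, hence fully wide, and $P_B(\tau')=+\infty$. The other sign is the same.
\end{proof}

A frame $A$ is \emph{deep} for $(\tau_0,\tau_2)$ if $P_A(\tau_0)=-\infty$ and $P_A(\tau_2)=+\infty$.

\begin{prop} \label{rigid}
Let $A$ and $B$ be deep for $(\tau_0,\tau_2)$.
\begin{enumerate}
\item[(i)] Suppose that $A$ and $B$ see each other, and that $P_A(\tau)$ and $P_B(\tau)$ are both finite for some $\tau$. Then $d(A\zeta,B)=0$ for some $\zeta\in\cZ$. If $B$ is instead deep for $(\tau_2,\tau_0)$, the same holds with $\zeta\in\hZ\setminus\cZ$.
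\item[(ii)] Suppose that $d(Af^j,Bf^j)\leq\eta$ for all $j\geq 0$, or for all $j\leq 0$. Then $d(A,B)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The numbers $P_A(B)$ and $P_B(A)$ are finite. In case (i) this follows from Proposition~\ref{behr}(ii), and in case (ii) from $d(A,B)\leq\eta$. We claim that \emph{a $\tau_2$-segment which is fully wide in one of the two frames is fully wide in the other, and likewise for fully tall $\tau_0$-segments.} If not, by (a) and symmetry there is such a segment $\alpha$ for $A$ which shrinks in $B$. It shrinks forward if it is a $\tau_2$-segment, and backward if it is a $\tau_0$-segment. In case (i) this contradicts Proposition~\ref{behr}(i).

In case (ii) we may assume that the frames are close for $j\geq 0$. If $\alpha$ is a $\tau_2$-segment, then its diameter in $Af^j$ is at most $3\eta$ for large $j$, so it is not fully wide in $A$. Let then $\alpha$ be a $\tau_0$-segment. Choose $j_0<0$ so that in $Bf^{j_0}$ it lies in a small disk missing two zeros $z,z'$. Call the union of the vertical prongs at a zero, cut off at half the size of its standard neighborhood, the \emph{star} of the zero. For large $j_1\geq 0$, the stars of $z$ and $z'$ drawn in $Bf^{j_1}$ are tiny in $Bf^{j_0}$. So there is a path $\gamma$, made of boundedly many $B$-segments, which runs over both stars and avoids $\alpha$. By (b), $\gamma$ is vertical in $A$. None of its segments is fully tall in $A$, as $P_A(B)$ is finite. Hence $\gamma$ shrinks backward in $A$.

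Now look at $\gamma$ in $Af^{j_1}$. It has a subpath which stays within $\eta$ of the star of $z$ and comes within $\eta$ of each tip. This subpath must meet a horizontal prong. The sector between two consecutive vertical prongs is a rectangle. If the subpath kept a positive distance from $z$, it would have a point at positive horizontal distance from the vertical sides of such a sector. Being vertical, it could never leave that sector. But there are at least three tips, and a sector is close to only two of them. So the distance from $\gamma$ to $z$ is zero, and the same goes for $z'$. As $f$ fixes $z$ and $z'$, the diameter of $\gamma$ is at least $\dist(z,z')$ in every $Af^j$. This contradiction proves the claim.

Next, let $\alpha$ be any path which shrinks forward in $B$. For each large $j$ it misses $E_0$ or $E_1$ in $Bf^j$. It is then disjoint from a $\tau_2$-segment crossing that square horizontally, and this segment is wide in $Bf^{j-1}$. Letting $j$ grow slowly along the sequence, we get a $\tau_2$-segment disjoint from $\alpha$ which is fully wide in $B$, and so also in $A$. Thus $\alpha$ is horizontal in $A$. Likewise, a path which shrinks backward in $B$ is vertical in $A$, and the roles of $A$ and $B$ can be exchanged.

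By (a), a path therefore has diameter zero in $A$ if and only if it has diameter zero in $B$. So $A^{-1}B$ and its inverse converge uniformly along $\omega$ to a homeomorphism $\zeta$ and its inverse. Applying the last paragraph to leaf segments shows that $\zeta^{\pm1}$ preserve both foliations, so $\zeta\in\cZ$. In case (ii), $\zeta$ is the identity by the choice of $\eta$. For the last sentence of (i), repeat the proof with the two directions exchanged in the frame $B$.
\end{proof}

We return to single frames, and call $A$ \emph{$R$-deep} for $(\tau_0,\tau_2)$ if $P_A(\tau_0)\leq-R$ and $P_A(\tau_2)\geq R$.

\begin{cor} \label{gap}
There is $\eta_0\in(0,\eta]$ with the following property. For every $\epsilon>0$ there is $R$ such that, if $A$ and $B$ are $R$-deep for the same pair and $d(A,B)\leq\eta_0$, then $d(A,B)\leq\epsilon$.
\end{cor}

\begin{proof}
Otherwise, for every $n$ there are deep sequences with $0<d(A,B)\leq\eta\lambda^{-n}$. By Proposition~\ref{rigid}(ii) there is a first $j\geq0$ with $d(Af^j,Bf^j)>\eta$, and $j>n$. The frames $Af^{j-1}$ and $Bf^{j-1}$ are at distance at least $\eta/\lambda$, and they are within $\eta$ at that step and at the $n$ preceding ones. A diagonal sequence, as $n\to\infty$, contradicts the case $j\leq0$ of Proposition~\ref{rigid}(ii).
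\end{proof}

\begin{rk}
Proposition~\ref{rigid}(i) is an analogue for the sphere of the metric weak proper discontinuity proved in positive genus by Choi \cite{C}, and on the torus by Hensel and Le Roux \cite{HL}. The comparison of curves with leaves by means of crossings also appears in \cite{BHW2, C}. On the sphere, a homeomorphism can exchange a small disk with its complement. We rule this out by marked points in (i), and by zeros in (ii).
\end{rk}

\subsection{Counting axes with weights} \

Name the ten chosen fixed points $p_1,p_2,q_1,\ldots,q_4,o_1,\ldots,o_4$. Choose continuous maps $\beta\colon\Sigma\to[0,1]$ and $v\colon\Sigma\to\R^2$ which are constant near each fixed point of $f$ and $\hZ$-invariant on the set of fixed points. We require
\[
\beta(p_1)=1,\qquad v(q_1)=(1,0),\qquad v(q_3)=(0,1),
\]
and that all other values of $\beta$ and $v$ at the ten points are zero. For $x,y\in\Sigma^4$ put
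\begin{align*}
T(x)&=\bigl(\min\{\beta(x_1),\beta(x_2)\}-\max\{\beta(x_3),\beta(x_4)\}\bigr)_+ ,\\
S(y)&=\det\bigl(v(y_1)-v(y_2),\,v(y_3)-v(y_4)\bigr),\\
W(x,y)&=\frac14\sum_{\pi}\sgn(\pi)\,T(x^\pi)\,S(y^\pi),
\end{align*}
where $\pi$ runs over the permutations of the four indices. Then $W$ satisfies the \emph{five-term relation}: for $x,y\in\Sigma^5$, the alternating sum of its values on the five ways of omitting an index is zero. Indeed, writing $\beta$ as the integral of the indicators of its superlevel sets reduces this to the case where $\beta$ takes only the values $0$ and $1$. All five terms then vanish unless $\beta$ splits the indices into a pair and a triple. In that case three terms remain, and they cancel by linearity of the determinant.

Let $L$ be a large integer and $\rho=\lfloor\sqrt L\rfloor$. Error terms $o(1)$ refer to $L\to\infty$ and are uniform in all frames and points. Given a triple of frames $\sigma=(\tau_0,\tau_1,\tau_2)$, a pair $(A,l)$ of a frame and an integer $l\leq L$ is \emph{admissible} if
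\begin{equation} \label{adm}
P_A(\tau_0)\leq-\rho,\qquad \rho\leq P_A(\tau_1)\leq l-\rho,\qquad P_A(\tau_2)\geq l+\rho .
\end{equation}
Its \emph{first} and \emph{last} frames are $A$ and $A^+=Af^l$, and its \emph{center} is $Af^{P_A(\tau_1)}$. Its \emph{window} consists of the frames $Af^j$ with $-\rho/2\leq j\leq l+\rho/2$. All of these are $\rho/2$-deep for $(\tau_0,\tau_2)$.

Two admissible pairs are \emph{coaxial} if some frame in the window of one is within $\eta_0$ of some frame in the window of the other. Match the indices of the two windows at these frames. Applying Corollary~\ref{gap} step by step, we see that the windows are within $o(1)$ of each other along their whole overlap. By (\ref{robust}) for $\tau_1$, the overlap contains both centers, and the centers are at most one step apart. So being coaxial is an equivalence relation. We call its classes the \emph{axes} of $\sigma$.

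On an axis, declare one of the centers to be at time $0$. Every window on the axis is then indexed by an interval of times. For each time $j$ which occurs, choose one frame $F_j$ at that time; all others are within $o(1)$ of it. We make these choices equivariantly, which is possible since $\Homeo(\Sigma)$ acts freely on triples of frames. A \emph{cell} of the axis is a pair $(t,s)$ which occurs as the times of the first and last frames of an admissible pair. A frame $\tau$ \emph{meets} the axis at time $j$ if $P_A(\tau)=0$ for some frame $A$ at time $j$ in one of its windows. We will use two observations.
\begin{enumerate}
\item[(A1)] If $(t,s)$ is a cell, $t\leq t'\leq-\rho-1$ and $\rho+1\leq s'\leq s$, then $(t',s')$ is a cell. It is represented by shortening a pair which represents $(t,s)$.
\item[(A2)] Any two times at which $\tau$ meets an axis differ by at most $1$. This follows from (\ref{robust}), as all windows contain the times in $[-\rho,\rho]$.
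\end{enumerate}

For $Q\in\Sigma^4$ and an axis $\ax$, write $Q_j=F_j^{-1}Q$. Define the \emph{weight} and the \emph{size} of $\ax$ by
\[
w(\ax,Q)=\frac1{L^2}\sum_{(t,s)}W(Q_t,Q_s),\qquad
\mu(\ax,Q)=\frac1{L^2}\sum_{(t,s)}|W(Q_t,Q_s)|,
\]
where the sums run over the cells. For each axis, $w(\ax,\cdot)$ satisfies the five-term relation exactly. We do not control the total number of axes, so we will count only those of definite size.

If $|S(y)|\geq c$, then by compactness the pairs $y_1y_2$ and $y_3y_4$ are at distance at least some $c'>0$, and three of the four points are pairwise at least $c'$ apart. A \emph{type} consists of a permutation $\pi$ and a choice of three of the four points. A sequence of cells $(t,s)$, with $L\to\infty$, is \emph{recurrent} of a given type if, for some $c>0$, each of the following holds for a set of integers $j$ unbounded above and below:
\begin{itemize}
\item $T(Q^\pi_{t+j})\geq c$;
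\item $|S(Q^\pi_{s+j})|\geq c$, and the three chosen points of $Q_{s+j}$ are pairwise at least $c$ apart.
\end{itemize}
Write $Q^\pi=(x,x',y,y')$. For the first frame of a recurrent cell, the four pairs with one point in $\{x,x'\}$ and one in $\{y,y'\}$ are generic. At the times above, a small ball misses one of these two sets. For the last frame, the pairs $xx'$ and $yy'$ and the pairs in the chosen triple are generic. At the times above, a small ball contains at most one point of the triple. Consequently, if $(A,l)$ and $(B,l')$ represent recurrent cells of the same type, then
\begin{equation} \label{see}
\text{both } A \text{ and } A^+ \text{ see } B^+ .
\end{equation}

Fix $\theta>0$. For large $L$, on each axis of size at least $\theta$ we can \emph{select} cells carrying at least half of the size, and assign a type to each, so that every sequence of selected cells of one type is recurrent of that type. To do so, take a small $c>0$. First discard the cells such that, for every $\pi$, one of $T(Q_t^\pi)$ and $|S(Q_s^\pi)|$ is less than $c$. This loses $O(c)$ of the size. For every other cell there is a type such that $t$ lies in the set of times satisfying the first condition above, and $s$ lies in the set of times satisfying the second, with $c'$ as the bound on distances. In any set $J\subset[-L,L]$ of integers, all but $4cL+o(L)$ elements have, for every $n\leq\log L$, an $n$-th successor and an $n$-th predecessor in $J$ within distance $n2^n/c$. This is because the distances to the $n$-th successors add up to at most $2nL$. Discarding the cells for which $t$ or $s$ is exceptional loses a further $O(c)+o(1)$. So it suffices to take $c$ small compared to $\theta$.

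\begin{prop} \label{mass}
There is a constant $C_0$ such that, for every $\theta>0$ and all sufficiently large $L$, the sizes of those axes of $\sigma$ with $\mu(\ax,Q)\geq\theta$ add up to at most $C_0$, for all $\sigma$ and $Q$.
\end{prop}

\begin{proof}
Fix a type. For each axis of size at least $\theta$, and each $s$ which is the last time of a selected cell of this type, choose an admissible pair representing such a cell. Let $\mathcal G$ be the set of chosen pairs. Each $s$ belongs to at most $L$ cells, so it is enough to show $|\mathcal G|\leq CL$ with $C$ independent of $\theta$. By the definition of an axis, the last frames of distinct members of $\mathcal G$ are more than $\eta_0$ apart.

There is $K$, depending on $\theta$, such that for large $L$ any two members $(A,l)$ and $(B,l')$ satisfy
\begin{equation} \label{order}
P_{B^+}(A)\leq K,\qquad \max\{P_{B^+}(A^+),\,P_{A^+}(B^+)\}\geq-K .
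\end{equation}
To see this, pass to sequences and use (\ref{see}) and Proposition~\ref{behr}(ii). We have $P_{B^+}(\tau_0)=P_{B^+}(\tau_1)=-\infty$, while $P_A(\tau_0)=-\infty$ and $P_A(\tau_1)=+\infty$. This excludes $P_{B^+}(A)=+\infty$. If $P_{B^+}(A^+)=-\infty$, then taking $\tau=\tau_2$ and $\tau'=B^+$ gives $P_{A^+}(B^+)=+\infty$. This proves (\ref{order}). We take $K$ larger than the constant $C_f$ in (\ref{lip}).

Next, there is $C_1$, independent of $\theta$, such that for large $L$, any frame $\tau$ and any $|j|\leq K$, at most $C_1$ members of $\mathcal G$ have $P_{B^+}(\tau)=j$. Indeed, by Proposition~\ref{rigid}(i), in the limit the last frames of such members differ from one of them by distinct elements $\zeta f^i$ with $\zeta\in\mathcal R\cap\cZ$. By (\ref{robust}) and (\ref{lip}), $|i|$ is bounded by a universal constant.

Now fix $(A,l)\in\mathcal G$, and consider the members with $P_{B^+}(A^+)\geq-K$. For each of them, the sequence $P_{B^+}(Af^j)$, $0\leq j\leq l$, starts at most at $K$, ends at least at $-K$, and has steps of size at most $C_f$. So it starts or ends in $[-K,K]$, or else it passes through $[-C_f,C_f]$. The number of these members is therefore at most
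\[
C_1\bigl((2C_f+1)(L+1)+2(2K+1)\bigr).
\]
By (\ref{order}), of any two members at least one is counted in this way for the other. Hence $|\mathcal G|$ is at most twice this number plus one. For $L\geq K$ this is the bound we need.
\end{proof}

We now define a function on $\Sigma^4\times\Homeo(\Sigma)^3$ by
\[
m_\theta(Q;\sigma)=\sum_{\pi}\sgn(\pi)\sum_{\substack{\ax \text{ an axis of } \sigma^\pi\\ \mu(\ax,Q)\geq\theta}} w(\ax,Q),
\]
where $\pi$ runs over the permutations of the three frames. For an integer $\kappa$, let $m^{\kappa,L}$ be the average of the $m_\theta$ over the $\kappa$ thresholds $\theta=2^{-\kappa-1},\ldots,2^{-2\kappa}$. These functions are invariant under the diagonal action of $\Homeo(\Sigma)$. We write $\delta$ and $\partial$ for the homogeneous coboundary operators in the points and in the frames, respectively.

\begin{prop} \label{almost}
There is a constant $C$ such that, for every $\kappa$ and all sufficiently large $L$,
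\[
\|m^{\kappa,L}\|_\infty\leq C,\qquad \|\delta m^{\kappa,L}\|_\infty\leq C/\kappa,\qquad \|\partial m^{\kappa,L}\|_\infty\leq C/\kappa .
\]
\end{prop}

\begin{proof}
The first bound is Proposition~\ref{mass}. A value of $\delta m_\theta$ or $\partial m_\theta$ involves boundedly many ordered triples and quadruples. Let $n(\theta)$ be the total number of their axes of size at least $\theta$. By Proposition~\ref{mass}, the sum of $\theta\,n(\theta)$ over our dyadic thresholds is bounded by a universal constant. So it suffices to bound both values by $(4\theta+o(1))\,n(\theta)$.

For $\delta m_\theta$, consider an axis which has size at least $\theta$ for one of the five quadruples. By the five-term relation, its contribution is minus the sum of the terms we left out. There are at most four of these, each smaller than $\theta$ in absolute value.

A value of $\partial m_\theta$ is a signed sum over the $24$ ordered triples $\sigma$ taken from four frames. Let $\tau$ be the frame omitted from $\sigma$. Call a cell \emph{matched} if it is represented by a pair $(A,l)$ for which $P_A(\tau)$ lies in one of the three ranges in (\ref{adm}). Substituting $\tau$ for the frame in that range gives a triple $\sigma'$, of the opposite sign, for which $(A,l)$ is also admissible. By (\ref{robust}) the range does not depend on the choice of such a representative, and neither does the resulting cell for $\sigma'$. So we get an involution on the matched cells, which preserves the value of $W$ up to $o(1)$.

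An axis has only $O(\rho L)$ unmatched cells. Indeed, by (A1), all but $O(\rho L)$ of its cells $(t,s)$ are represented by shortening a pair which represents $(t-\rho,s+\rho)$. If such a cell is unmatched, then $\tau$ meets the axis within $\rho$ of $t$ or of $s$. By (A2), this happens for $O(\rho L)$ cells.

Finally, for a given axis of $\sigma$ and a given $\sigma'$, all partner cells lie on a single axis of $\sigma'$. This follows from (A2) applied to the middle frame of $\sigma'$. If that axis has size at least $\theta$, the contributions of these cells cancel up to $o(1)$. Otherwise they add up to at most $\theta+o(1)$. There are three choices of $\sigma'$, which gives the bound.
\end{proof}

\subsection{Evaluating the almost cocycles} \

Fix $\epsilon_0>0$ with $\lambda\epsilon_0\leq\eta_0/2$, such that $\beta$ and $v$ are constant on the $2\epsilon_0$-balls about the fixed points of $f$. Let $R$ be given by Corollary~\ref{gap} for $\epsilon_0$. The \emph{box} of one of our ten fixed points is the square of side $\xi$ centered at it, where $\xi$ is small in terms of these constants. Fix smooth closed disks $D_1$ and $D_2$ in the boxes of $p_1$ and $p_2$. Fix also a quadruple $Q=(x_1,x_2,x_3,x_4)$ of distinct points, with $x_1,x_2$ in the interior of $D_1$ and $x_3,x_4$ in the interior of $D_2$.

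Let $1\leq h\leq k$ be integers and put $\ell=hL$. A fixed power of $f$ stretches every box horizontally across every other. So there is a quadruple $y$ whose iterates $f^{-i}y$ have the following itinerary, where consecutive stages are separated by a bounded number of steps:
\begin{itemize}
\item the boxes of $(p_1,p_1,p_2,p_2)$, for $0\leq i\leq\ell$;
\item the boxes of $(q_1,q_2,q_3,q_4)$, for $2kL$ steps;
\item the boxes of $(o_1,o_2,o_3,o_4)$, for $2kL$ steps;
\item the boxes of $(p_1,p_1,p_2,p_2)$, at a final time $\ell+n$.
\end{itemize}
In each of the boxes of $p_1$ and $p_2$, the points whose first $\ell$ backward iterates stay in the box form a thin rectangle. Choose homeomorphisms $e_1,e_2,e_3$ supported in these two boxes as follows. The map $e_1^{-1}$ sends $D_1$ and $D_2$ into the thin rectangles and sends $Q$ to $y$. The map $e_2$ agrees with $f^{-\ell}e_1^{-1}$ near $D_1\cup D_2$. The map $e_3$ sends $Q$ to $f^{-\ell-n}y$. Put
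\[
a=e_1f^{\ell}e_2,\qquad g=e_2^{-1}f^{n}e_3 .
\]
Then $a$ is the identity near $D_1\cup D_2$, and $g$ fixes $Q$. After arbitrarily small perturbations of $e_2$ and $e_3$, we may assume in addition that $a$ and $g$ are $C^\infty$ diffeomorphisms and that $g$ is the identity near $Q$.

Let $u$ be \emph{any} homeomorphism which is supported in $D_1\cup D_2$ and fixes $Q$. It commutes with $a$. Let $\phi$ be either $ug$ or $aug$. In both cases $\phi=ef^Me_3$, with $(e,M)=(ue_2^{-1},n)$ or $(e,M)=(ue_1,\ell+n)$, and $e$ moves points by $O(\xi)$. We will find all axes of definite size, with any parameter between $L$ and $kL$ in place of $L$, for the following triples and their reorderings:
\begin{equation} \label{triples}
(a^{b_0},a^{b_1},a^{b_2}),\qquad (\phi^{b_0},\phi^{b_1},\phi^{b_2}),\qquad (1,a,aug).
\end{equation}
Here the exponents stay bounded as $L\to\infty$, and for the last triple we take $\phi=aug$.

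Consider the frames
\[
H_{bM+i}=\phi^b e f^i,\qquad b\in\Z,\quad 0\leq i<M .
\]
We have $H_{i+1}=H_if$ within each block of $M$ indices, and $d(H_if,H_{i+1})=O(\xi)$ between blocks. In these frames, $Q$ runs periodically through the itinerary above, with the first stage omitted when $\phi=ug$. Call the last $n$ indices of a block a \emph{separated stretch}. Give the vertex $V=\phi^b$ the index $i(V)=bM$, and when $\phi=aug$ give the vertex $a$ the index $\ell$. Then $d(V,H_{i(V)})=O(\xi)$.

By (\ref{mono}), a path which is wide in $H_{i+1}$ is wide in $H_i$, and one which is tall in $H_i$ is tall in $H_{i+1}$. Over any bounded range of $j$, the frames $H_if^j$ and $H_{i+j}$ are as close as we like once $\xi$ is small. So there is $R'$, depending only on $R$, such that for small $\xi$ and all $\zeta\in\mathcal R\cap\cZ$,
\begin{equation} \label{pingpong}
P_{H_i\zeta}(V)\geq R \ \text{ if } i\leq i(V)-R',\qquad
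P_{H_i\zeta}(V)\leq -R \ \text{ if } i\geq i(V)+R' .
\end{equation}
For the other $\zeta\in\mathcal R$ the two conclusions are exchanged. Moreover, $|P_{H_i}(V)|\to\infty$ when $i$ moves away from $i(V)$ and from the ends of its block.

Take a sequence of axes of size at least $\theta$, with $L\to\infty$ and arbitrary $u$, for an ordering $(\tau_0,\tau_1,\tau_2)$ of one of the triples (\ref{triples}). We use the conventions of Section~\ref{rigidity}. By (A2), we can choose a recurrent cell $(t,s)$ such that no $\phi^b$, with $b$ in our bounded range, meets the axis within $\rho$ of $t$ or $s$. Represent it by $(A,l)$. If its type splits $Q$ into $\{x_1,x_2\}$ and $\{x_3,x_4\}$, put $B=A^+$. Otherwise put $B=A$. In either case the pairs $x_1x_2$ and $x_3x_4$ are $B$-generic, and the numbers $P_B(\phi^b)$ are infinite.

We first locate $B$. Call a frame $\tau$ \emph{adapted} to an arc from $x_1$ to $x_2$ if $x_3$ and $x_4$ can be joined off the arc by boundedly many $\tau$-segments. By (a)--(c), in that case $P_B(\tau)=+\infty$ exactly when the arc is fully wide in $B$, and $P_B(\tau)=-\infty$ exactly when it is fully tall. Fix an arc $\alpha\subset D_1$ from $x_1$ to $x_2$. All powers of $a$ are adapted to $\alpha$. Since $P_B(\tau_0)=-\infty$ and $P_B(\tau_2)=+\infty$, the first triple in (\ref{triples}) cannot occur.

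For the other triples, the following frames are adapted to $\phi^b\alpha$: the last frame of block $b-1$, the vertices with index in block $b$, and the first frame of the separated stretch of block $b$. Indeed, up to one step of $f$, in each of them the arc lies in the box of $p_1$ while $x_3$ and $x_4$ lie in the box of $p_2$. So $P_B(H_i)$ takes opposite infinite values at the two ends of some separated stretch between $i(\tau_0)$ and $i(\tau_2)$. By (\ref{lip}), it is finite for some $i$ in this stretch, infinitely far from its ends. All pairs in $Q$ are $H_i$-generic, and the frames $B$ and $H_i$ see each other. The frame $H_i$ is deep for $(\tau_0,\tau_2)$ or for $(\tau_2,\tau_0)$. Proposition~\ref{rigid}(i), with $\tau=H_i$, now gives $d(H_i\zeta,B)=0$ for some $\zeta\in\mathcal R$, after a bounded change of $i$.

We next follow the window of $(A,l)$ from $B$, comparing $Bf^j$ with $H_{i\pm j}\zeta$, where the sign is $+$ for $\zeta\in\cZ$. Suppose that the two are within $\eta_0$, and that the index $i\pm j$ has stayed at least $R'$ away from $i(\tau_0)$ and $i(\tau_2)$. By (\ref{pingpong}) and Corollary~\ref{gap} they are then within $\epsilon_0$. So the next two frames are within $\lambda\epsilon_0+O(\xi)\leq\eta_0$. The index cannot come within $R'$ of $i(\tau_0)$ or $i(\tau_2)$ inside the window, since $P_{Bf^j}(\tau_0)$ or $P_{Bf^j}(\tau_2)$ would then be bounded, by (\ref{lip}) and the remark after it. Thus the whole window is within $\epsilon_0$ of consecutive frames $H_{i'}\zeta$.

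Apart from the bounded transitions, the factors $T$ vanish along these frames outside the first stage of the itinerary, and the factors $S$ vanish outside the second. By recurrence, $A$ lies in a first stage and $A^+$ lies in a second stage, each infinitely far from the ends of its stage. In particular $\phi=aug$. Since $l\leq kL$ and the third stage has length $2kL$, these two stages belong to the same block, and $\zeta\in\cZ$. By (\ref{robust}) and (\ref{pingpong}), the index of $\tau_1$ lies between those of $A$ and $A^+$, up to a bounded error. This forces $(\tau_0,\tau_1,\tau_2)=(1,a,aug)$.

For this triple and $\zeta\in\mathcal R\cap\cZ$, the pair $(H_i\zeta,l)$ satisfies (\ref{adm}) whenever $2\rho\leq i\leq\ell-2\rho$ and $i+l\geq\ell+2\rho$, with $l\leq kL$. These pairs define $\nu$ distinct axes, and we have shown that for large $L$ no other axis has size at least $\theta$. On each of them the index $\ell$ is at time $O(1)$. By the step-by-step comparison above, every window on these axes follows the frames $H_i\zeta$ and stops short of the index $0$. So if the parameter is $jL$, with $1\leq j\leq k$, the cells are the pairs $(t,s)$ with
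\[
-hL\leq t<0<s,\qquad s-t\leq jL,
\]
up to $O(\rho L)$ exceptions. All but $O(L)$ of them have $W(Q_t,Q_s)=1$. The weight and the size of each of these axes therefore tend to
\[
\frac{j^2-(j-h)_+^2}{2j^2}\ \geq\ \frac1{2k}.
\]
We take $\kappa$ large, then $L$ large, and put $m_j=(2j^2/\nu)\,m^{\kappa,jL}$. Together with Proposition~\ref{almost}, this proves:

\begin{prop} \label{summary}
For every $k$ there is a constant $C$ such that for every $N\geq1$ the following exist: invariant functions $m_1,\ldots,m_k$ on $\Sigma^4\times\Homeo(\Sigma)^3$ with
\[
\|m_j\|_\infty\leq C,\qquad \|\delta m_j\|_\infty\leq 1/N,\qquad \|\partial m_j\|_\infty\leq 1/N,
\]
and $a_h,g_h\in\Diff^\infty_+(\Sigma)$ for $1\leq h\leq k$, where $a_h$ is the identity on $D_1\cup D_2$ and $g_h$ is the identity near $Q$. For every homeomorphism $u$ supported in $D_1\cup D_2$ and fixing $Q$, they satisfy:
\begin{enumerate}
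\item[(i)] $m_j(Q;\phi^{b_0},\phi^{b_1},\phi^{b_2})=0$ for $\phi\in\{a_h,\,ug_h,\,a_hug_h\}$ and $|b_i|\leq N$;
\item[(ii)] $m_j(Q;1,a_h,a_hug_h)$ is within $1/N$ of $j^2-(j-h)_+^2$.
\end{enumerate}
\end{prop}

\section{Point stabilizers and bounded classes} \label{proofs}

We first establish the inequality which contradicts Proposition~\ref{summary}(ii). Recall that a bounded real $2$-cocycle $c$ on a group $\Gamma$ defines a central extension of $\Gamma$ by $\R$, with a homogeneous quasimorphism $\psi$ which is the identity on $\R$. The formula
\[
\hat c(g,g')=\psi(\tilde g\tilde g')-\psi(\tilde g)-\psi(\tilde g')
\]
does not depend on the lifts. It defines the \emph{homogeneous representative} of the bounded class of $c$, which is the unique representative vanishing on all cyclic subgroups; see \cite[Chapter~2]{Fr}. It depends linearly on the class and commutes with restriction to subgroups. If $c$ already vanishes on the cyclic groups generated by $g$, $g'$ and $gg'$, then $\hat c(g,g')=c(g,g')$.

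\begin{prop} \label{saturate}
Let $U$ be a subgroup of $\Gamma$ such that any two elements of $\Gamma$ can be simultaneously conjugated into $U$. Let $c$ be a bounded $2$-cocycle on $\Gamma$ and let $\epsilon>0$. Then there are $u_1,\ldots,u_M\in U$ such that
\[
\Bigl|\frac1M\sum_{i=1}^M\hat c(a,u_ig)\Bigr|\leq\epsilon
\]
for all $g\in\Gamma$ and all $a\in\Gamma$ centralizing $U$.
\end{prop}

\begin{proof}
We work in the central extension and omit the tildes. The quasimorphism $\psi$ is conjugation invariant and additive on commuting elements. Lifts of commuting elements commute: if $xyx^{-1}=yz$ with $z\in\R$, then $\psi(y)=\psi(y)+z$.

Let $\Delta=\sup|\hat c|$ be the defect of $\psi$. Since $\psi(x^{-1})=-\psi(x)$, there are $x,y$ with
\[
\psi(xy)-\psi(x)-\psi(y)\geq\Delta-\epsilon/2 .
\]
After a conjugation, both lie over $U$. Put $u_i=(xy)^ix^{M-i}$ for $0\leq i\leq M$. The word $au_ig$ is obtained from $u_{i-1}g$ by inserting $ay$ at a single place, so
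\[
\psi(au_ig)\leq\psi(u_{i-1}g)+\psi(a)+\psi(y)+\Delta .
\]
Summing over $i$ gives
\begin{align*}
\sum_{i=1}^M\hat c(a,u_ig)&\leq\psi(u_0g)-\psi(u_Mg)+M\bigl(\psi(y)+\Delta\bigr)\\
&\leq M\bigl(\psi(x)+\psi(y)-\psi(xy)+\Delta\bigr)+2\Delta\ \leq\ M\epsilon/2+2\Delta .
\end{align*}
For $M\geq4\Delta/\epsilon$ this is the required upper bound. Replacing $(a,g)$ by $(a^{-1},ag)$ changes the sign of each term and gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $G=\Diff^r_+(S^2)$. We use the resolution of Monod and Nariman \cite{MN}. A \emph{fat point} is the germ at $0$ of an orientation-preserving $C^r$ embedding $\R^2\to S^2$. Let $X_p$ be the set of $(p+1)$-tuples of fat points with distinct centers. The group $G$ acts transitively on $X_p$, and the stabilizer $G_Y$ of a tuple $Y$ consists of the elements which are the identity near its centers. Consider the double complex
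\[
C^{p,q}=\ell^\infty(X_p\times G^{q+1})^G,\qquad D=\delta+(-1)^p\partial .
\]
Its rows, augmented by $\ell^\infty(G^{q+1})^G$, are exact. A contracting homotopy inserts an extra fat point and takes the limit along an ultrafilter on fat points whose centers leave every finite set. So the total complex computes $H^*_b(G)$.

By the Eckmann--Shapiro lemma, the $p$-th column computes the bounded cohomology of the stabilizer of a tuple in $X_p$. For $p=0$ and $p=1$, the stabilizers are the compactly supported groups $\Diff^r_c(\R^2)$ and $\Diff^r_c(S^1\times\R)$. Both are boundedly acyclic for every $r$, by \cite[Theorem~1.6]{MN}. Hence the subcomplex $\mathcal K$ formed by the columns $p\geq2$ satisfies $H^n(\mathcal K)\cong H^n_b(G)$ for $n\geq3$.

Suppose that $H^5_b(G)$ and $H^6_b(G)$ are both finite dimensional, and put $k=\dim H^5_b(G)+1$. A bounded operator between Banach spaces whose image has finite codimension in a closed subspace has closed image. So $D$ has closed image on $\mathcal K^4$ and on $\mathcal K^5$, and the open mapping theorem applies to both maps.

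For each $N$, regard the functions $m_j^N$ given by Proposition~\ref{summary} as elements of $C^{3,2}$, by evaluating them on the centers of the fat points. They are within $O(1/N)$ of cocycles of $\mathcal K$. Some linear combination of these $k$ cocycles, with coefficients satisfying $\max_j|c_j^N|=1$, is equal to $Db^N$, where the norm of $b^N\in\mathcal K^4$ is bounded independently of $N$. Comparing components, we get
\begin{equation} \label{primitive}
\partial b^N_{2,2}=O(1/N),\qquad
\sum_jc^N_jm^N_j=\delta b^N_{2,2}-\partial b^N_{3,1}+O(1/N).
\end{equation}

Choose fat points centered at $x_1,\ldots,x_4$, and denote them and their quadruple $Q$ by the same letters. For a subtuple $Y$ of $Q$, let $\Gamma_Y$ be the group of all sequences $(g_N)$ in $G_Y$. Define
\begin{align*}
b_Y(g,g')&=\lim_\omega\, b^N_{2,2}(Y;1,g_N,g_Ng'_N) \quad\text{for triples } Y,\\
m(g,g')&=\lim_\omega\,\sum_jc_j^N\,m_j^N(Q;1,g_N,g_Ng'_N),
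\end{align*}
and put $c_j=\lim_\omega c^N_j$. By (\ref{primitive}), these are bounded $2$-cocycles on $\Gamma_Y$ and $\Gamma_Q$. On $\Gamma_Q$, the bounded class of $m$ is the alternating sum of the classes of the four $b_Y$. Therefore
\begin{equation} \label{four}
\hat m=\hat b_{x_2x_3x_4}-\hat b_{x_1x_3x_4}+\hat b_{x_1x_2x_4}-\hat b_{x_1x_2x_3}\quad\text{on }\Gamma_Q .
\end{equation}

Let $U_i<\Gamma_Q$ consist of the sequences supported in $D_i$, and let $a_h,g_h\in\Gamma_Q$ be the sequences given by Proposition~\ref{summary}. By parts (i) and (ii) of that proposition,
\begin{equation} \label{value}
\hat m(a_h,uu'g_h)=\sum_{j=1}^kc_j\bigl(j^2-(j-h)_+^2\bigr)\quad\text{for all } u\in U_1,\ u'\in U_2 .
\end{equation}

On the other hand, let $Y=(x_1,x_2,x_3)$. Any two elements of $G_Y$ are the identity on a small disk about $x_3$, and some element of $G_Y$ carries the complement of this disk into the interior of $D_1$. Doing this for each $N$, we see that Proposition~\ref{saturate} applies to $U_1<\Gamma_Y$ and $b_Y$. The elements $u_i\in U_1$ which it provides also work for $(x_1,x_2,x_4)$. Indeed, an element of $G$ supported in $D_2$ carries the first triple to the second. It centralizes $U_1$, and by $G$-invariance it conjugates one cocycle to the other. In the same way, one family $u'_{i'}\in U_2$ works for both $(x_1,x_3,x_4)$ and $(x_2,x_3,x_4)$.

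The groups $U_1$ and $U_2$ commute with each other and with $a_h$. So each of the four terms in (\ref{four}), evaluated at $(a_h,u_iu'_{i'}g_h)$ and averaged over $i$ and $i'$, is at most $\epsilon$ in absolute value. Since $\epsilon$ is arbitrary, (\ref{value}) gives
\[
\sum_{j=1}^kc_j\bigl(j^2-(j-h)_+^2\bigr)=0\qquad\text{for } h=1,\ldots,k .
\]
The case $h=k$ says that $\sum_j c_jj^2=0$. Hence $\sum_jc_j(j-h)^2_+=0$ for $h=0,\ldots,k-1$. This system is triangular with ones on the diagonal, so every $c_j$ is zero. This contradicts $\max_j|c_j|=1$.
\end{proof}

\begin{rk}
The hypothesis of Proposition~\ref{saturate} holds for three marked points because the boundary of $D_1$ cuts off only one of them. With four points this curve is essential, which is what allows (\ref{value}). This also explains why the argument does not apply to the boundedly acyclic group $\Homeo_c(\R^2)$ of \cite{MM}. There the point at infinity serves as an extra marked point for every tuple.
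\end{rk}

It remains to pass from the sphere to the ball.

\begin{proof}[Proof of Corollary~\ref{corball}]
By \cite[Corollary~G]{FMN}, the restriction homomorphism $\Homeo_+(D^n)\to\Homeo_+(S^{n-1})$ induces an isomorphism in bounded cohomology in all degrees. We take $n=3$ and apply Theorem~\ref{mainthm} with $r=0$.
\end{proof}

\begin{thebibliography}{111}

\bibitem{Be} Jason Behrstock; \emph{``Asymptotic geometry of the mapping class group and Teichm\"uller space,''} Geom. Topol. 10 (2006), 1523--1578.

\bibitem{BHW} Jonathan Bowden, Sebastian Hensel, and Richard Webb; \emph{``Quasi-morphisms on surface diffeomorphism groups,''} J. Amer. Math. Soc. 35 (2022), 211--231.

\bibitem{BHW2} Jonathan Bowden, Sebastian Hensel, and Richard Webb; \emph{``Towards the boundary of the fine curve graph,''} preprint, 2024.

\bibitem{Bra} Michael Brandenbursky; \emph{``Bounded cohomology of transformation groups in all degrees,''} arXiv:2610.11327.

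\bibitem{Br} Robert Brooks; \emph{``Some remarks on bounded cohomology,''} Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton University Press, 1981, 53--63.

\bibitem{C} Inhyeok Choi; \emph{``Metric weak proper discontinuity for pseudo-Anosov maps,''} arXiv:2506.21214.

\bibitem{FLP} Albert Fathi, Fran\c{c}ois Laudenbach, and Valentin Po\'enaru; \emph{``Travaux de Thurston sur les surfaces,''} Ast\'erisque 66--67 (1979).

\bibitem{FMN} Francesco Fournier-Facio, Nicolas Monod, and Sam Nariman, with an appendix by Alexander Kupers; \emph{``The bounded cohomology of transformation groups of Euclidean spaces and discs,''} arXiv:2405.20395.

\bibitem{Fr} Roberto Frigerio; \emph{``Bounded cohomology of discrete groups,''} Mathematical Surveys and Monographs 227, Amer. Math. Soc., 2017.

\bibitem{HL} Sebastian Hensel and Fr\'ed\'eric Le Roux; \emph{``Rotation sets and axes in the fine curve graph for torus homeomorphisms,''} arXiv:2509.26156.

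\bibitem{MM} Shigenori Matsumoto and Shigeyuki Morita; \emph{``Bounded cohomology of certain groups of homeomorphisms,''} Proc. Amer. Math. Soc. 94 (1985), 539--544.

\bibitem{M} John Milnor; \emph{``On the existence of a connection with curvature zero,''} Comment. Math. Helv. 32 (1958), 215--223.

\bibitem{MN} Nicolas Monod and Sam Nariman; \emph{``Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups,''} Invent. Math. 232 (2023), 1439--1475.

\bibitem{So} Teruhiko Soma; \emph{``Existence of non-Banach bounded cohomology,''} Topology 37 (1998), 179--193.

\bibitem{V} William A. Veech; \emph{``Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards,''} Invent. Math. 97 (1989), 553--583.

\bibitem{W} John W. Wood; \emph{``Bundles with totally disconnected structure group,''} Comment. Math. Helv. 46 (1971), 257--273.

\bibitem{Z} Zixiang Zhou; \emph{``Bounded cohomology of diffeomorphism groups of higher dimensional spheres,''} arXiv:2411.14059.

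\end{thebibliography}
\end{document}
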